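\documentclass{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\eps{\varepsilon}
\newcommand\tw{\widetilde}
\newcommand\ip[2]{\langle #1,#2\rangle}
\newcommand\one{\mathbf 1}

\title{A Polynomial-Time Algorithm\\ for Alexandrov's Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By Alexandrov's Theorem, a sphere glued from Euclidean triangles with
total angle at most $2\pi$ at each vertex is the surface of exactly one
convex polyhedron. Kane, Price, and Demaine showed how to approximate
this polyhedron in pseudopolynomial time. We compute its vertices in
time polynomial in their number and in the logarithms of the inverse
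error and of the aspect ratio of the input. The method is a convex
program whose optimal value is the total mean curvature of the unknown
polyhedron, and whose sensitivities are its dihedral angles. We also
prove that the polyhedron depends on the metric in a H\"older fashion,
however small the curvatures of its vertices.
\end{abstract}

\section{Introduction}

Alexandrov's Theorem \cite{Ale} says that the surfaces of convex
polyhedra can be recognized from within. Glue Euclidean triangles into a
sphere so that the angles at each vertex add up to at most $2\pi$. The
resulting metric $M$ is then isometric to the surface of a convex
polyhedron $P$, possibly a doubly covered polygon, and the isometry
$\iota:M\to\R^3$ is unique up to congruence. The edges of $P$ need have
nothing to do with the sides of the triangles, and the original proof
does not tell us how to find them. Demaine and O'Rourke
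\cite[Open Problem 23.22]{DO} asked for a polynomial-time algorithm or a
numerical procedure that finds $P$.

Sabitov's algebraic method \cite{Sab} involves polynomials of exponential
degree \cite{FP}. Bobenko and Izmestiev \cite{BI} supplied a numerical
procedure, which reaches $P$ by integrating a differential equation.
Kane, Price, and Demaine \cite{KPD} bounded the cost of this integration
by
\[
 \tw O\bigl(n^{915/2}S^{832}/(\eps^{121}\eps_1^{445}\eps_8^{617})\bigr).
\]
Here $n$ is the number of vertices, $S$ is the ratio of the largest to
the smallest length scale, the defects lie between $\eps_1$ and
$2\pi-\eps_8$, and $\eps$ is an accuracy parameter. Their output is an
embedding that is nearly isometric and nearly convex. We know of no later
improvement, and theirs is the bound quoted in recent work \cite{Fer}.

We replace this pseudopolynomial bound by a polynomial one. The
\emph{aspect ratio} $r$ of a triangulation is its longest edge divided by
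its smallest altitude. Its logarithm is at most polynomial in the bit
length of the input. Throughout, $\tw O$ hides powers of $\log(nr/\eps)$.

\begin{theorem}\label{thm:main}
Let $M$ be a convex metric of diameter $D$, given by a triangulation with
vertices $v_1,\dots,v_n$, $n\ge4$, and aspect ratio $r$. Let
$0<\eps<1/2$. In time $\tw O(n^{10})$ on a real RAM one can compute
\begin{enumerate}
\item points $p_i\in\R^3$ with $|p_i-\iota(v_i)|\le\eps D$ for all $i$,
  for a suitable placement of $P$; and
\item an $\eps$-accurate $\eps$-convex embedding of $M$ that sends each
  $v_i$ to $p_i$.
\end{enumerate}
If the edge lengths are rational, the input has $L$ bits, and every edge
is a union of at most $\chi$ shortest paths, then the same can be done on
a Turing machine in time polynomial in $L$, $\chi$, and $\log(1/\eps)$.
\end{theorem}

For $n=3$ the polyhedron is simply the triangle formed by the three
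distances. No lower bound on the defects is assumed, and $P$ may be flat.
The Turing machine bound is polynomial whenever the input edges are
shortest paths. If $r$ is enormous compared with $S$, one can first pass
to the Delaunay triangulation in time $\tw O(n^3S/\eps_8)$
\cite[Section~7]{KPD}. Its edges are at least the least distance between
vertices and its circumradii are at most $D$, so its aspect ratio is at
most $4S^2$. Thus Theorem~\ref{thm:main} improves on \cite{KPD} in every
parameter.

Two things are not achieved. We do not decide exactly which segments are
edges of $P$, since we only approximate the dihedral angles. And for
arbitrary triangulations our bound counts real operations rather than bit
operations. The only reason is a preprocessing step due to Dubois
\cite{Dub}, which has been analyzed on the real RAM.

Our approach is as follows. Every edge of $P$ is a shortest path on $M$,
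so there are only $\binom n2$ candidates. Give each end of each candidate
a number $y_{ij}$, subject to $y_{ij}+y_{ji}\le d_{ij}$, where $d_{ij}$
is the length of the path. Think of $y_{ij}$ as a price for bending
there. Let each vertex fold itself into the cheapest convex cone,
ignoring all other vertices. The total cost is a concave function of the
prices. We show that its maximum is $\sum\beta_{ij}d_{ij}$, where the
$\beta_{ij}$ are the exterior dihedral angles of $P$. The ellipsoid
method finds this maximum. Relaxing one constraint slightly and solving
again reveals $\beta_{ij}$, and the angles give the polyhedron.

The functional behind \cite{BI} is not concave \cite{Izm11}. Izmestiev
\cite{Izm08} found a concave principle for convex \emph{caps}, but we
know of none for closed polyhedra. The identity behind our program is a
discrete relative of Herglotz's proof of rigidity \cite{Her}. Its local
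ingredient, Lemma~\ref{lem:bend}, belongs with the proofs of Cauchy's
theorem by Pogorelov \cite{Pog} and Volkov \cite{Vol56}, and its
infinitesimal form is the positivity of Schlenker's quadratic invariant
\cite{Sch}. We claim no novelty for that lemma, but we prove it in the
form we need. We use Alexandrov's Theorem itself and do not reprove it.

To remove all dependence on small defects we perturb the metric, so we
must bound the effect on $P$. Volkov \cite{Vol68} published a H\"older
estimate for all convex surfaces, but Prosanov \cite{Pro} reports that
important steps of its proof could not be reconstructed. We therefore
prove the estimate we need (Theorem~\ref{thm:stable}), which may be of
independent interest.

Section~\ref{sec:background} sets up notation, and
Section~\ref{sec:main} gives the main argument.
Section~\ref{sec:curves} compares convex curves on the sphere, and
Section~\ref{sec:objective} evaluates the objective and its sensitivity.
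Section~\ref{sec:perturb} treats the perturbation, and
Section~\ref{sec:paths} computes the shortest paths.

\section{Background and Notation}\label{sec:background}

\subsection{Geometric notions}

\begin{definition}
A \emph{convex metric} $M$ is a sphere glued from Euclidean triangles,
with total angle $\alpha_i\le2\pi$ at each vertex $v_i$. The
\emph{defect} is $\delta_i=2\pi-\alpha_i$. The triangulation $T$ may have
loops and multiple edges. A \emph{geodesic} is a locally straight path
with no vertex in its interior. We also write $v_i$ for $\iota(v_i)$.

An \emph{embedding} is a piecewise linear map $M\to\R^3$. It is
\emph{$\eps$-accurate} if it changes lengths by a factor of at most
$1+\eps$. It is \emph{$\eps$-convex} if its exterior dihedral angles are
within $\eps$ of $[0,\pi]$ modulo $2\pi$. These are the notions of
\cite{KPD}, phrased so as to allow a flat $P$; in particular an embedding
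need not be injective.
\end{definition}

\begin{definition}
A \emph{convex curve} of length $\alpha<2\pi$ is a counterclockwise
unit-speed parametrization $\gamma:\R/\alpha\Z\to S^2$ of the boundary of
a convex spherical region. The region may degenerate to an arc. We use
only \emph{polygons} and \emph{smooth curves}, and the latter always have
positive geodesic curvature $k$. Write $C(\gamma)\subset\R^3$ for the
convex cone over the region and $\nu=\gamma\times\gamma'$ for the inner
normal. The \emph{curvature measure} $\beta_\gamma$ is $k\,d\theta$ for a
smooth curve, and consists of the exterior angles for a polygon. Its mass
is at most $2\pi$.
\end{definition}

Any two points of the region are at spherical distance at most
$\alpha/2$. Let $o\in C(\gamma)$ be the unit vector along
$\gamma(0)+\gamma(\alpha/2)$. The distances from any $\gamma(\theta)$ to
these two points sum to at most $\alpha/2$ and differ by at most the
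distance between the two points. Adding their cosines gives
\begin{equation}\label{eq:center}
 \ip{\gamma(\theta)}o\ge\cos(\alpha/4)>0\quad\text{for all }\theta .
\end{equation}

Call a function $f$ on $\R/\alpha\Z$ \emph{sublinear} if $f''+f\ge0$ as a
distribution. If $w\in C(\gamma)$, then $\ip\gamma w$ is sublinear.

When $\delta_i>0$, the directions at $v_i$ form a circle
$\R/\alpha_i\Z$, which $\iota$ maps to a convex polygon $\gamma_i$, the
\emph{link}. Its cone is the tangent cone of $P$ at $v_i$. Its exterior
angles are the exterior dihedral angles of $P$.

\begin{lemma}\label{lem:semi}
Let $a\in P$ and $\rho=\frac12|\iota-a|^2$. Along any unit-speed
geodesic, $\rho''\le1$ as a distribution, with equality along straight
segments of $\R^3$. The derivative of $\rho$ at $v_i$ in direction
$\theta$ is $-\ip{\gamma_i(\theta)}{a-v_i}$.
\end{lemma}
\begin{proof}
Along the geodesic $x(s)$ we have $\rho'=\ip{x'}{x-a}$, which grows at
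rate $1$ inside faces. At an edge, $x'$ jumps along the inward bisector
of the dihedral angle. This bisector has nonnegative inner product with
$a-x$.
\end{proof}

\subsection{Notation for bounds}

Only the logarithms of our bounds affect the running time, so we do not
track exponents. Each statement has a parameter $\Lambda\ge2$. We write
$X\lesssim Y$ if $X\le\Lambda^CY$ for an absolute constant $C$. Thus
$X\gtrsim1$ means $X\ge\Lambda^{-C}$. A number is \emph{sufficiently
small} if it is at most $\Lambda^{-C}$ for a large enough absolute
constant $C$. In the end $\Lambda$ will be a power of $nr/\eps$.

\begin{definition}
A convex metric is \emph{$\Lambda$-tame} if $4\le n\le\Lambda$, its
diameter is at most $1$, and all the $\alpha_i$, all the $\delta_i$, and
all distances between vertices are at least $1/\Lambda$.
\end{definition}

\subsection{Geodesic data}

Let $M$ be $\Lambda$-tame. For each pair $\{i,j\}$ fix one shortest path
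between $v_i$ and $v_j$. Let $d_{ij}$ be its length, and let
$\theta_{ij}\in\R/\alpha_i\Z$ be its direction at $v_i$. These numbers
and the $\alpha_i$ are the \emph{geodesic data}. The $n-1$ directions at
$v_i$ form its \emph{grid}, which divides the circle into \emph{gaps}.

An edge of $P$ is the only shortest path between its ends. So every
corner of $\gamma_i$ lies on the grid. Let $\beta_{ij}=\beta_{ji}$ be the
exterior dihedral angle if $v_iv_j$ is an edge of $P$, and $0$ otherwise.

\begin{lemma}\label{lem:gaps}
Every gap at $v_i$ has length $g$ with $1\lesssim g\le\pi-\delta_i/2$.
\end{lemma}
\begin{proof}
A gap lies in a side of $\gamma_i$, so $g\le\alpha_i/2$. Let its ends be
$\theta_{ij},\theta_{ik}$, with $d_{ij}\le d_{ik}$. On a convex surface,
the ends of a hinge of shortest paths are no farther apart than those of
the same hinge in the plane (the Alexandrov--Toponogov comparison). So
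the point at distance $d_{ij}$ along the path to $v_k$ is within $g$ of
$v_j$, and $d_{ik}\ge d_{ij}+d_{jk}-g$. The hinge at $v_j$ has angle at
most $\pi-\delta_j/2$, so
$d_{ik}^2\le(d_{ij}+d_{jk})^2-2d_{ij}d_{jk}(1-\cos(\delta_j/2))$.
Together these give $g\gtrsim1$.
\end{proof}

Given values $y$ on a grid, let $f_y$ be the continuous function that
takes these values and satisfies $f''+f=0$ on each gap. The \emph{kink}
at a grid point is the jump of $f_y'$ there, a linear function of $y$.
So $f_y$ is sublinear just when all kinks are nonnegative.
Lemma~\ref{lem:gaps} has three consequences. First,
$|f_y|,|f_y'|\lesssim|y|_\infty$. Second, $y\ge0$ implies $f_y\ge0$.
Third, each kink of the constant vector $\one$ is $\gtrsim1$, being the
sum of $\tan(g/2)$ over the two adjacent gaps.

\section{Main Theorem}\label{sec:main}

In this section we prove Theorem~\ref{thm:main}, using results from the
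later sections. Until the final proof, $M$ is $\Lambda$-tame.

For values $y_i=(y_{ij})_{j\ne i}$ on the grid at $v_i$, define
\[
 \Phi_i(y_i)=\inf_c\int f_{y_i}\,d\beta_c ,
\]
where $c$ ranges over all convex polygons of length $\alpha_i$, with
corners anywhere. As an infimum of linear functions, $\Phi_i$ is concave.
Its Lipschitz constant is $\lesssim1$. Consider the convex program
\begin{equation}\label{eq:program}
 \text{maximize }\sum_i\Phi_i(y_i)\quad\text{subject to}\quad
 y_{ij}+y_{ji}\le d_{ij},\quad\text{all kinks}\ge0,\quad|y_{ij}|\le2 .
\end{equation}
It depends only on the geodesic data. Let $V$ be its value. Let
$V_{ij}(t)$ be its value when the one bound $d_{ij}$ is raised to
$d_{ij}+t$.

\begin{theorem}\label{thm:program}
We have $V=\sum_{i<j}\beta_{ij}d_{ij}$. For every $a\in P$, the point
$y^a_{ij}=\ip{\gamma_i(\theta_{ij})}{a-v_i}$ is optimal. For every pair
and all sufficiently small $t>0$,
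\[
 \beta_{ij}-\frac1\Lambda\le\frac{V_{ij}(t)-V}t\le\beta_{ij}.
\]
\end{theorem}
\begin{proof}
The link $\gamma_i$ competes in the infimum defining $\Phi_i$. So every
feasible $y$ satisfies
\[
 \sum_i\Phi_i(y_i)\le\sum_{i<j}\beta_{ij}(y_{ij}+y_{ji})
 \le\sum_{i<j}\beta_{ij}d_{ij}.
\]
We have $f_{y^a_i}=\ip{\gamma_i}{a-v_i}$, which is sublinear and at most
$1$ in absolute value. By Lemma~\ref{lem:semi},
$y^a_{ij}+y^a_{ji}\le d_{ij}$, with equality on the edges of $P$. So
$y^a$ is feasible and makes the second inequality tight. It makes the
first one tight by Lemma~\ref{lem:bend}. This proves the first two
claims.

The same chain of inequalities gives $V_{ij}(t)\le V+t\beta_{ij}$. If
$\beta_{ij}\le1/\Lambda$, the lower bound follows from $V_{ij}(t)\ge V$.
Otherwise, Lemma~\ref{lem:sens} provides an $a$ for which adding $t$ to
$y^a_{ij}$ keeps the kinks nonnegative and gains at least
$t(\beta_{ij}-1/\Lambda)$.
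\end{proof}

\begin{lemma}\label{lem:solve}
Given the geodesic data to $O(\log\Lambda)$ bits, all the $\beta_{ij}$
can be computed to within $2/\Lambda$ using $n^{10}\log^{O(1)}\Lambda$
arithmetic operations. On a Turing machine the time is polynomial in $n$
and $\log\Lambda$.
\end{lemma}
\begin{proof}
By Theorem~\ref{thm:program} it suffices to solve $O(n^2)$ programs of
the form \eqref{eq:program} to accuracy $\Lambda^{-O(1)}$. Each has
$N=n(n-1)$ variables and $O(N)$ linear constraints. Its feasible set $Y$
contains a cube of side $\gtrsim1$ around $\one/(4\Lambda)$. Hence
rounding the constraints inward to $O(\log\Lambda)$ bits changes the
value negligibly.

Write $F$ for the objective, fix $\xi=\Lambda^{-C}$, and run the
central-cut ellipsoid method \cite[Chapter~3]{GLS}. If the center $y$
violates a constraint, cut with that constraint. Otherwise apply
Lemma~\ref{lem:oracle} at each vertex. This gives a linear form $G$ with
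$F\le G+n\xi$ on $Y$ and $G(y)\le F(y)+n\xi$. Record $G(y)$ and keep the
half-space $\{G\ge G(y)\}$. Any feasible point discarded in this way has
value at most $G(y)+n\xi$.

After $O(N^2\log\Lambda)$ steps, the ellipsoid is too small to contain
the copy of $Y$ shrunk by the factor $\xi$ toward a maximizer. So the
largest recorded number differs from the optimum by $\lesssim\xi$. Each
step costs $N^2\log^{O(1)}\Lambda$ operations, and polynomially many bits
of precision suffice \cite[Theorem~3.2.1]{GLS}.
\end{proof}

A $\Lambda$-tame metric is also tame for every larger parameter. So
Lemma~\ref{lem:solve} achieves any accuracy $\Lambda^{-O(1)}$ at the same
asymptotic cost. It remains to turn angles into coordinates.

\begin{lemma}\label{lem:build}
Let $\tau$ be sufficiently small. Given the geodesic data and the
$\beta_{ij}$ to within $\tau$, one can compute in
$n^2\log^{O(1)}(1/\tau)$ operations points $p_i$ with
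$|p_i-v_i|\lesssim\tau$, and an $\eps$-accurate $\eps$-convex embedding
with these vertices, where $\eps\lesssim\tau$.
\end{lemma}
\begin{proof}
Let $H$ be the graph of those pairs whose approximate angle exceeds
$2\tau$. It consists of edges of $P$, and contains every edge with
$\beta_{ij}>3\tau$.

Consider an arc of $\gamma_i$ of length $g\le\pi$ with no direction of
$H$ in its interior. Its total curvature is at most $3n\tau$, so its ends
are at distance at least $g-3n\tau$. That distance is also at most
$\alpha_i-g$. Hence $g\le(\alpha_i+3n\tau)/2$, which is less than both
$\alpha_i$ and $\pi-\delta_i/4$. So $H$ meets every vertex, and every
corner of every face of $H$ is less than $\pi-\delta_i/4$. The faces are
flat, so by Gauss--Bonnet they are disks, and hence convex polygons. In
particular $H$ is connected.

The frame $(\gamma_i,\gamma_i',\nu_i)$ moves around a link by a rotation
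about $\nu_i$ for each gap and a rotation by $\beta_{ij}$ about
$\gamma_i$ at each grid point. If $v_iv_j$ is an edge of $P$, then
$v_j=v_i+d_{ij}\gamma_i(\theta_{ij})$. The frame at $v_j$ just before
$\theta_{ji}$ is $(-\gamma_i,-\gamma_i',\nu_i)$, taken just after
$\theta_{ij}$, because both lie on the same face. Fix one vertex and one
frame, and propagate along a spanning tree of $H$ using the approximate
angles. The frames have error $O(n^2\tau)$, and the resulting points
$p_i$ have error $O(n^3\tau)$.

Triangulate each face of $H$ by diagonals, and map each triangle affinely
to the corresponding points $p_i$. The faces have sides $\gtrsim1$ and
angles at distance $\gtrsim1$ from $0$ and $\pi$, so the triangles have
altitudes $\gtrsim1$. Within a face, $\iota$ bends along at most $3n$
chords, by at most $3\tau$ each. So the differential of our map differs
from that of $\iota$ by $\lesssim\tau$ everywhere. Accuracy and convexity
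follow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Scale $M$ so that its longest edge is between $1/(8n)$ and $1/(4n)$. Its
diameter is then less than $1/2$ and its altitudes are at least
$1/(8nr)$. The diameter and all distances between vertices are at least
the smallest altitude.

Apply Lemma~\ref{lem:round} with $\Lambda=16nr$ and
$\eta=(\eps/\Lambda)^C$, for a large constant $C$. This gives a metric
$M_1$ with all defects at least $\eta$, and a piecewise linear map
$M\to M_1$ of distortion at most $1+\eps/3$. By
Theorem~\ref{thm:stable}, the two polyhedra can be placed so that
corresponding points are within $\eps D/2$.

The metric $M_1$ is $(1/\eta)$-tame. Compute its geodesic data by
Lemma~\ref{lem:paths}, and then apply Lemmas~\ref{lem:solve}
and~\ref{lem:build} to it. Composing the resulting embedding with the map
$M\to M_1$ gives the required output.
\end{proof}

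\section{Comparing Convex Curves}\label{sec:curves}

We work with smooth curves and then pass to the limit. Every convex
polygon is a limit of smooth curves of the same length, with the
parametrizations converging uniformly and the curvature measures weakly.
To see this, project centrally to the tangent plane at $o$, round the
corners and bow the sides, and rescale to restore the length.

Let $\alpha<2\pi$, and let $f$ be smooth and $\alpha$-periodic with
$f''+f>0$. We have $(f^2+f'^2)'=2f'(f''+f)$. At a maximum of $f^2+f'^2$
this forces $f'=0$ and $f''\le0$, and so $f>0$. Thus
\begin{equation}\label{eq:mu0}
 \mu_0(f):=\max\sqrt{f^2+f'^2}=\max f .
\end{equation}
For $\mu>\mu_0(f)$, put
\[
 p=\sqrt{\mu^2-f^2-f'^2},\qquad k=\frac{f''+f}p,\qquad
 \omega(f,\mu)=\int_0^\alpha\frac{\mu p}{\mu^2-f^2}\,d\theta .
\]
The Euler--Lagrange expression of this integrand is $\mu(f''+f)/p^3$. So
\begin{equation}\label{eq:variation}
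 \frac d{dt}\Big|_{t=0}\omega(f+t\varphi,\mu)
 =\mu\int_0^\alpha\frac{f''+f}{p^3}\,\varphi\,d\theta .
\end{equation}

\begin{lemma}\label{lem:smooth}
There is exactly one $\mu=\mu(f)$ with $\omega(f,\mu)=2\pi$. It varies
smoothly with $f$, and $\omega(f,\mu)<2\pi$ for $\mu>\mu(f)$. Up to
rotation, there is exactly one pair of a smooth convex curve $\gamma$ and
a vector $w$ interior to $C(\gamma)$ with $f=\ip\gamma w$. For this pair,
$|w|=\mu(f)$ and the curvature is $k$.
\end{lemma}
\begin{proof}
For any $\mu>\mu_0$, let $\gamma:\R\to S^2$ be the curve with curvature
$k$ and a fixed initial frame, so that $\gamma''=-\gamma+k\nu$ and
$\nu'=-k\gamma'$. Differentiation shows that $w=f\gamma+f'\gamma'+p\nu$
is constant, of length $\mu$. The longitude of $\gamma$ about $w$
increases at the rate $\mu p/(\mu^2-f^2)$. So after one period the frame
has rotated about $w$ by the angle $\omega$. If $\omega=2\pi$, then
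$\gamma$ is closed and simple with $k>0$, hence convex. In that case $w$
is interior to $C(\gamma)$, because $\ip\nu w=p>0$. Conversely, any pair
$(\gamma,w)$ as in the statement arises in this way, with $\mu=|w|$.

As $\mu\to\infty$, we have $\omega\to\alpha<2\pi$. Choose $b>0$ with
$f''+f>b$. Applying \eqref{eq:mu0} to $f-b$ gives $p^2\ge2b(\mu-f)$. The
integrand of $\omega$ is therefore at least $\sqrt{b/(2(\mu-f))}$, and
$\omega\to\infty$ as $\mu\downarrow\mu_0$.

Now vary $(f,\mu)$, and write a dot for the derivative. The frame at
$\theta$ undergoes the infinitesimal rotation
$x(\theta)=\int_0^\theta\dot k\gamma$, so that $\dot\gamma=x\times\gamma$.
Where $\omega=2\pi$, this gives
\begin{equation}\label{eq:closing}
 \int_0^\alpha\dot k\,\gamma\,d\theta=\dot\omega\,w/\mu .
\end{equation}
If only $\mu$ increases, then $\dot k<0$. Pair \eqref{eq:closing} with
$o$ and use \eqref{eq:center}: we get $\partial_\mu\omega<0$ at every
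solution of $\omega=2\pi$. So the solution is unique, and it is smooth by
the implicit function theorem.
\end{proof}

\begin{lemma}\label{lem:bend}
Let $\gamma$ and $c$ be convex polygons of the same length, and let
$w\in C(\gamma)$. Then
\[
 \int\ip\gamma w\,d\beta_c\ge\int\ip\gamma w\,d\beta_\gamma .
\]
\end{lemma}
\begin{proof}
By approximation we may take both curves smooth and $w$ interior. Let
$f=\ip\gamma w$, and let $g=\ip cz$ for some $z$ interior to $C(c)$.
Lemma~\ref{lem:smooth} gives a smooth family $(\gamma_t,w_t)$, with
curvatures $k_t$, for the functions $f_t=(1-t)f+tg$. Put
$\phi(t)=\int f_tk_t$. By \eqref{eq:closing}, $\int\dot k_t\gamma_t=0$.
Hence $\phi'(t)=\int(g-f)k_t$. If $\phi$ is concave, then
\[
 \int fk_0=\phi(0)\le\phi(1)-\phi'(1)=\int fk_1,
\]
which is the claim.

Drop the subscript $t$. The curve $x$ is closed, with $x'=\dot k\gamma$.
Since $g-f=\ip{x\times\gamma}w+\ip\gamma{\dot w}$, we have
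\[
 \phi''=\int(g-f)\dot k=\int\det(x,x',w)\,d\theta .
\]
The right side is linear in $w$, and is unchanged by adding a constant to
$x$. So it suffices to show that it is nonpositive when $w$ is replaced
by a point of $\gamma$. Call that point $\gamma(0)$, and assume $x(0)=0$.

Project along $\gamma(0)$. For $0<\theta<\alpha$, the projection of
$\gamma(\theta)$ points along a unit vector $e$, whose angle $\psi$
increases from $0$ to $\pi$. Write the projection of $x$ as
$ae+be^\perp$. Its derivative is parallel to $e$, so $db=-a\,d\psi$. Also
$b$ vanishes at both ends. The integral equals
\[
 \int(b^2\,d\psi-b\,da)=\int_0^\pi\bigl(b^2-(db/d\psi)^2\bigr)\,d\psi ,
\]
which is nonpositive by Wirtinger's inequality.
\end{proof}

The next lemma is used only in Section~\ref{sec:perturb}. It needs no
lower bound on $2\pi-\alpha$.

\begin{lemma}\label{lem:compare}
Let $\gamma,\tw\gamma$ be convex polygons of lengths
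$\alpha=\lambda\tw\alpha$ and $\tw\alpha$, both at least $1/\Lambda$. Let
$w\in C(\gamma)$ and $z\in C(\tw\gamma)$, with $|z|\le|w|\le1$. Suppose
that $m>0$ and
\[
 \ip{\tw\gamma(\theta)}z\ge\ip{\gamma(\lambda\theta)}w+m
\]
at every corner $\theta$ of $\tw\gamma$. Then
$m\lesssim|\lambda-1|^{2/7}$.
\end{lemma}
\begin{proof}
After dividing by $|w|$, we may assume $|w|=1$. Put $\eta=|\lambda-1|$,
$f=\ip\gamma w$, and $g=\ip{\tw\gamma}z$. Since $m\le2$, we may assume
$\eta<m/100$. The function $f(\lambda\theta)+|\lambda^2-1|$ is sublinear.
On each side of $\tw\gamma$ we have $g''+g=0$, and the sides are shorter
than $\pi$. So the hypothesis extends to all $\theta$, with a loss of at
most $3\eta$. By approximation we may then assume that the curves are
smooth, that $w$ and $z$ are interior, and that
$g(\theta)\ge f(\lambda\theta)+3b$ everywhere, where $b=m/4$.

By Lemma~\ref{lem:smooth}, $\omega(f,1)=2\pi$ and $\omega(g,1)\le2\pi$.
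Let $f_1=f+b$, so that $\max f_1\le1-2b$. By \eqref{eq:variation} we have
$\frac d{dt}\omega(f+t,1)\ge t\alpha$ for $0\le t\le b$. Hence
\[
 \omega(f_1,1)\ge2\pi+\alpha b^2/2 .
\]
The function $F(\theta)=f_1(\lambda\theta)$ satisfies $F''+F>0$ and
$F\le g$. Applying \eqref{eq:variation} along the segment from $F$ to $g$
gives $\omega(F,1)\le2\pi$. Finally, $1-f_1^2-f_1'^2\ge b$ by
\eqref{eq:mu0}, so a change of variable gives
$|\omega(F,1)-\omega(f_1,1)|=O(\eta b^{-3/2})$. Hence
$\alpha b^{7/2}=O(\eta)$.
\end{proof}

\section{Evaluating the Objective}\label{sec:objective}

Fix a vertex of a $\Lambda$-tame metric and drop its index. Let
$\theta_l$ be the grid points in cyclic order, and let $g_l$ be the
length of the gap after $\theta_l$. There are at least three gaps. By
Lemma~\ref{lem:bend}, to evaluate $\Phi(y)$ it is enough to write $f_y$
as $\ip cw$ with $w\in C(c)$.

\subsection{The cheapest folding}

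Let $f=f_y$ be sublinear. The quantity $f^2+f'^2$ is constant on each
gap; let $\mu_0(y)^2$ be its maximum. For $\mu\ge\mu_0(y)$, the gap after
$\theta_l$ is the base of a spherical triangle whose other sides are
$\arccos(y_l/\mu)$ and $\arccos(y_{l+1}/\mu)$. This triangle degenerates
just when $f^2+f'^2=\mu^2$ on the gap. Let $\psi_l$ be its apex angle,
and put $\omega(y,\mu)=\sum_l\psi_l$.

Write $R_l=\sqrt{\mu^2-y_l^2}$, which is at least half the kink at
$\theta_l$. When the $R_l$ are positive,
\[
 \cos\psi_l=\frac{\mu^2\cos g_l-y_ly_{l+1}}{R_lR_{l+1}},
\]
and the two base angles at $\theta_l$ are
$A_l^\pm=\arccos\bigl(\pm f'(\theta_l\pm)/R_l\bigr)$. Put
\begin{equation}\label{eq:B}
 B_l(y,\mu)=\pi-A_l^+-A_l^-
 =\int_{f'(\theta_l-)}^{f'(\theta_l+)}\frac{ds}{\sqrt{\mu^2-y_l^2-s^2}} .
\end{equation}
This is nonincreasing in $\mu$. Where $R_l\gtrsim1$ for all $l$ and
$\mu\lesssim1$, the angles $\psi_l$ and $B_l$ are arccosines of Lipschitz
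expressions. They are therefore H\"older continuous in $y$, $\mu$, and
the gaps, with exponent $1/2$ and constant $\lesssim1$.

Call $y$ \emph{strict} if all its kinks are positive. For strict $y$,
call $(y,\mu)$ \emph{closed} if $\omega(y,\mu)=2\pi$, or if
$\mu=\mu_0(y)$ and $\omega(y,\mu)<2\pi$.

\begin{lemma}\label{lem:closed}
Let $y$ be strict. Then $\mu_0(y)=\max f_y$, and $(y,\mu)$ is closed for
some $\mu$. For any such $\mu$, there is a convex polygon $c$ with
$\Phi(y)=\int f_y\,d\beta_c$ whose exterior angle at each $\theta_l$ is
$B_l(y,\mu)$. If $\omega<2\pi$, then $c$ has one more corner, of exterior
angle $2\pi-\omega$, at the maximum point of $f_y$. It has no other
corners.
\end{lemma}
\begin{proof}
Take a gap on which $f^2+f'^2=\mu_0^2$. Comparison with the adjacent
gaps, across positive kinks, shows that $f'>0$ at its left end and $f'<0$
at its right end. So $f$ attains the value $\mu_0$ at an interior point
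of this gap. For $\mu=\mu_0$ the apex lies on the base at that point, and
$\psi_l=\pi$. Since $\omega\to\alpha<2\pi$ as $\mu\to\infty$, a closed
pair exists by continuity.

Consider a closed pair. If $\mu>\mu_0$, the triangles are nondegenerate
and fit together around a common apex. If $\mu=\mu_0$, exactly one
triangle degenerates, since there are at least three and $\omega\le2\pi$.
The others form a fan of angle $\omega-\pi\le\pi$, whose two outer radii
make up the base of the degenerate triangle. In both cases we obtain a
simple polygon $c$ with the stated nonnegative exterior angles, so $c$ is
convex. Let $w\in C(c)$ be $\mu$ times the apex. Then $f=\ip cw$, and
Lemma~\ref{lem:bend} finishes the proof.
\end{proof}

\begin{lemma}\label{lem:oracle}
Let $f_y$ be sublinear, $|y|_\infty\le2$, and $\xi\gtrsim1$. In
$n\log^{O(1)}\Lambda$ operations on numbers of $O(\log\Lambda)$ bits, one
can compute a linear form $G$ such that $G(y)\le\Phi(y)+\xi$, and
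$\Phi(y')\le G(y')+\xi$ whenever $|y'|_\infty\le2$.
\end{lemma}
\begin{proof}
Choose $s=\Lambda^{-C}$ small compared with $\xi$, and put
$y^\circ=y+s\one$. For $|u|\le s/2$, all kinks of $y^\circ+u\one$ are
$\gtrsim1$, and so the H\"older bounds apply. It suffices to approximate
the form $y'\mapsto\int f_{y'}\,d\beta_c$ for the polygon $c$ of a closed
pair $(y^\circ+u\one,\mu)$. Indeed, this form is at least $\Phi$
everywhere and equals $\Phi$ at $y^\circ+u\one$.

Choose $e=\Lambda^{-C'}$ much smaller than $s$, and evaluate all angles
to accuracy $e/(10n)$. If the computed value of $\omega(y^\circ,\mu_0)$
is below $2\pi-2e$, then this pair is closed. Its extra corner lies in
the gap with the largest computed $\psi_l$, since all the other apex
angles are below $\pi-e$. We can then write down the form.

Otherwise, note that $\omega\le\alpha+O(n/\mu)$ for $\mu\ge\Lambda^{O(1)}$.
So bisection finds, in $O(\log\Lambda)$ steps, a value $\mu\lesssim1$ with
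$|\omega(y^\circ,\mu)-2\pi|\le3e$. Return
$G(y')=\sum_lB_l(y^\circ,\mu)\,y'_l$. To justify this, differentiate the
spherical law of cosines. For $\mu>\mu_0$ it gives
\[
 \frac{\partial\omega}{\partial y_l}
 =\frac{\mu\,(\cot A_l^++\cot A_l^-)}{R_l^2}\ge\frac{B_l}\mu\gtrsim1 .
\]
If $\omega>2\pi$, decrease $u$ from $0$ until $\omega=2\pi$. If
$\omega<2\pi$, increase $u$ until $\omega=2\pi$ or $\mu_0=\mu$. Either
way we reach a closed pair $(y^\circ+u\one,\mu)$ with $|u|\lesssim e$.
Its extra corner, if any, has angle at most $3e$. Its other angles differ
from the coefficients of $G$ by $\lesssim\sqrt e$.
\end{proof}

\subsection{Bounding the sensitivity}

Write $e_j$ for the coordinate vector of the grid point $\theta_{ij}$.

\begin{lemma}\label{lem:sens}
Suppose $\beta_{ij}\ge1/\Lambda$. There is an $a\in P$ such that, for all
sufficiently small $t>0$, the vector $y^a_i+te_j$ has nonnegative kinks
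and
\[
 \Phi_i(y^a_i+te_j)\ge\Phi_i(y^a_i)+t\bigl(\beta_{ij}-\Lambda^{O(1)}\sqrt t\bigr).
\]
\end{lemma}
\begin{proof}
Take a face of $P$ at the edge $v_iv_j$, and let $v_iv_k$ be its other
edge at $v_i$. The corresponding side of the link $\gamma=\gamma_i$ has
length $\gtrsim1$. So some direction on that side is at spherical
distance $\gtrsim1$ from all $n-1$ points $\gamma(\theta_l)$. Let $a$ be
the point of the segment $v_jv_k$ in this direction. Put $y=y^a_i$ and
$\mu=|a-v_i|$.

We have $\mu\gtrsim1$. The distances from the chosen direction to the
points $\gamma(\theta_l)$ are also at most $\pi-\delta_i/2$, so every
$R_l\gtrsim1$. Since $a-v_i\in C(\gamma)$, the exterior angle $\beta_l$
of $\gamma$ at $\theta_l$ equals $B_l(y,\mu)$. Since $a$ lies on a face
at $v_iv_j$, the kink of $y$ at $\theta_{ij}$ is
$R_j(1-\cos\beta_j)\gtrsim1$. Adding $te_j$ lowers this kink by
$\lesssim t$ and lowers no other. This proves the first claim.

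For $0<s\le t$, the vector $\hat y=y+te_j+s\one$ is strict. Let
$(\hat y,\hat\mu)$ be closed, with polygon $c$ and angles
$\hat\beta_l=B_l(\hat y,\hat\mu)$. Choose $\mu_1>\mu_0(\hat y)$ with
$0\le\mu_1-\mu\lesssim t$. By H\"older continuity,
$|B_l(\hat y,\mu_1)-\beta_l|\le E$ for all $l$, where $E\lesssim\sqrt t$.

If $\hat\mu\le\mu_1$, then $\hat\beta_j\ge\beta_j-E$, by the monotonicity
of \eqref{eq:B}. If $\hat\mu>\mu_1$, then $c$ has no extra corner, and
$\hat\beta_l\le\beta_l+E$ for all $l$. In this case
Lemma~\ref{lem:bend} with $w=o$ gives
\[
 \sum_l(\hat\beta_l-\beta_l)\ip{\gamma(\theta_l)}o\ge0 .
\]
By \eqref{eq:center}, $(\beta_j-\hat\beta_j)\sin(\delta_i/4)\le nE$. So
in both cases $\beta_j-\hat\beta_j\lesssim\sqrt t$. Finally,
$f_{\hat y}\ge f_y$ everywhere, with excess at least $t$ at
$\theta_{ij}$. Hence
\[
 \Phi(\hat y)=\int f_{\hat y}\,d\beta_c
 \ge\int f_y\,d\beta_c+t\hat\beta_j\ge\Phi(y)+t\hat\beta_j .
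\]
Now let $s\to0$.
\end{proof}

\section{Perturbing the Metric}\label{sec:perturb}

An \emph{$\eta$-family} is a continuous family $M_t$, $0\le t\le1$, of
convex metrics on one combinatorial triangulation $T$, with the following
properties.
\begin{enumerate}
\item We have $n\le\Lambda$. Edges and diameters are at most $1$, and
  altitudes are at least $1/\Lambda$.
\item All defects are positive for $t>0$.
\item The identification of any two members, affine on each triangle, has
  distortion at most $1+\eta$.
\end{enumerate}
By the first property, every angle of $T$ is at least $1/\Lambda$.

\subsection{Rounding}

We use the edge vectors of an unfolding as coordinates, as Thurston does
in \cite{Thu}.

\begin{lemma}\label{lem:round}
Let $M$ have $n\le\Lambda$ vertices, edges and diameter at most $1/2$,
and altitudes at least $2/\Lambda$. For sufficiently small $\eta$, there
is a $\Lambda^{O(1)}\eta$-family with $M_0=M$ such that all defects of
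$M_1$ are distinct and at least $\eta$. The triangles of $M_1$ and the
rotations that glue them have rational coordinates with
$O(n\log(1/\eta))$ bits. They can be computed in $n^2\log^{O(1)}(1/\eta)$
operations, and in polynomial time on a Turing machine.
\end{lemma}
\begin{proof}
Take a spanning tree of $T$, rooted at a vertex $v_1$ with
$\delta_1\ge\pi/n$. Cut along the tree and develop the resulting disk in
the complex plane. A tree edge $e$ gives two boundary sides. Adding up
the turning angles between them shows that their vectors are $z_e$ and
$-\zeta_ez_e$, where $\zeta_e$ is the product of $e^{\mathrm i\delta_j}$
over the vertices below $e$. The boundary closes up, so
\[
 \sum_e(1-\zeta_e)z_e=0 .
\]
The product of the $\zeta_e$ over the edges at the root is
$e^{-\mathrm i\delta_1}$, which is at distance $\gtrsim1$ from $1$. So
some edge $e_0$ has $|1-\zeta_{e_0}|\gtrsim1$.

Increase each $\delta_j$, $j\ne1$, by between $\eta$ and $2\eta$, so that
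$e^{\mathrm i\delta_j}$ becomes a rational point of the unit circle with
$O(\log(1/\eta))$ bits. There is room to make all the defects distinct,
including $\delta_1=4\pi-\sum_{j\ne1}\delta_j$. Round each $z_e$,
$e\ne e_0$, to a rational point within $\eta$. For $0\le t\le1$,
interpolate these changes linearly and solve the closing equation for
$z_{e_0}$.

The corners of the disk move by $\lesssim\eta$, and paired sides keep
equal lengths. So the triangles glue to a metric $M_t$ with distortion
$1+\Lambda^{O(1)}\eta$. The computation of turning angles shows that
$M_t$ has the prescribed defects modulo $2\pi$. By continuity it has them
exactly.
\end{proof}

\subsection{Bounding the effect on the polyhedron}

\begin{theorem}\label{thm:stable}
In an $\eta$-family, the isometries $\iota_0$ and $\iota_1$ can be placed
so that $|\iota_0(x)-\iota_1(x)|\lesssim\eta^{1/8}$ for all $x$.
\end{theorem}

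We may assume that $\eta$ is sufficiently small. The defects sum to
$4\pi$, and each is at most $2\pi-1/\Lambda$. So there are three vertices
whose defects are $\gtrsim1$ throughout the family. We call them
\emph{sharp}.

Let $v$ be sharp, and let $o$ be the vector of \eqref{eq:center} for its
link. Call $\ip{x-v}o$ the \emph{height} of $x$. Every edge of the
polyhedron at $v$ rises to a height of at least some $h_0\gtrsim1$. So
below height $h_0$ the polyhedron coincides with its tangent cone. In
particular, the other vertices have height at least $h_0$, and intrinsic
distances from $v$ up to $h_0$ equal the distances in $\R^3$. Fix
$h\gtrsim1$ with $h\le\min(h_0/4,1/(2\Lambda))$, such that all points of
height at most $h$ lie within $h_0/2$ of $v$. The numbers $h_0$ and $h$
can be chosen uniformly over the family.

The next lemma is a maximum principle for distance functions, in the
spirit of the rigidity arguments surveyed by Sen'kin \cite{Sen}.

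\begin{lemma}\label{lem:max}
Let $M,\tw M$ be members of the family with positive defects, and let
$\iota,\tw\iota$ be their isometries onto the surfaces of $P,\tw P$. Put
$\rho=\frac12|\iota-\iota(v)|^2$ and
$\tw\rho=\frac12|\tw\iota-\tw\iota(v)|^2$. If $\tw\rho-\rho\le h^2/4$
everywhere, then $\tw\rho-\rho\lesssim\eta^{1/4}$ everywhere.
\end{lemma}
\begin{proof}
Take $o$ and heights from $\tw P$. Let $\Omega$ be the part of the
surface of height at least $h$. Outside $\Omega$ and on its boundary,
both functions are given by intrinsic distances, so they differ by
$O(\eta)$. Put $\sigma=\eta^{1/4}$. For $0\le s\le h$, put
\[
 a_s=\tw\iota(v)+so\in\tw P,\qquad
 U_s=\tfrac12(1+\sigma)|\tw\iota-a_s|^2+2\sigma-\rho .
\]
On $\Omega$ we have $U_s\le\tw\rho-\rho+3\sigma-sh/2$. Hence $U_h<0$ on
$\Omega$. Likewise $U_s<0$ on $\partial\Omega$ for
$s\ge s_1:=8\sigma/h$.

We first show that $U_s$ is almost convex along any segment in a face of
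$\tw P$. Such a segment crosses $\lesssim1$ edges of $T$. To see this,
cut it into $\lesssim1$ pieces, each of which either crosses at most one
edge or stays in the cone around a vertex, where it subtends an angle
less than $\pi$. In $M$ the segment becomes a broken geodesic, whose
velocity changes by $O(\eta)$ at each crossing. By Lemma~\ref{lem:semi},
$\rho''\le(1+\eta)^2$ along it, apart from upward jumps of $\rho'$ of
total size $\lesssim\eta$. The first term of $U_s$ has second derivative
$1+\sigma$. So $U_s$ exceeds its larger endpoint value by
$\lesssim\eta$. Each face meets $\Omega$ in a convex polygon, whose
corners are vertices or points of $\partial\Omega$. Therefore, for
$s_1\le s\le h$,
\begin{equation}\label{eq:almost}
 U_s\le0\text{ at all vertices other than }v
 \quad\Longrightarrow\quad U_s\lesssim\eta\text{ on }\Omega .
\end{equation}
If this premise holds for $s=s_1$, we are done, because
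$U_{s_1}\ge\tw\rho-\rho-s_1$.

Otherwise there is an $s\in[s_1,h]$ for which the maximum of $U_s$ over
these vertices is exactly $0$. Suppose it is attained at $v_i$, with
links $\gamma$ and $\tw\gamma$. Put
\[
 w=\iota(v)-\iota(v_i)\in C(\gamma),\qquad
 z=(1+\sigma)\bigl(a_s-\tw\iota(v_i)\bigr)\in C(\tw\gamma).
\]
The equation $U_s(v_i)=0$ reads $|w|^2=|z|^2/(1+\sigma)+4\sigma$. Since
$|z|\le1+\sigma$, it follows that $|z|\le|w|\le1$.

Let $\theta$ be a corner of $\tw\gamma$, and let $x$ be the point at
distance $h$ along the corresponding edge of $\tw P$. Then $x\in\Omega$.
The segment from $v_i$ to $x$ lies in one triangle of $T$. So in $M$ it
is a geodesic of length $h+O(\eta)$, whose direction differs from
$\lambda\theta$ by $\lesssim\eta$. Here $\lambda=\alpha_i/\tw\alpha_i$,
and $|\lambda-1|\lesssim\eta$. By \eqref{eq:almost} and
Lemma~\ref{lem:semi},
\[
 -h\ip{\tw\gamma(\theta)}z+h\ip{\gamma(\lambda\theta)}w+\sigma h^2/2
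 \le U_s(x)-U_s(v_i)+\Lambda^{O(1)}\eta\lesssim\eta .
\]
So Lemma~\ref{lem:compare} applies with $m=\sigma h/3$. It gives
$\eta^{1/4}\lesssim\eta^{2/7}$, which is false for sufficiently small
$\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
Up to congruence, $\iota_t$ depends continuously on $t$. This is the
usual consequence of compactness and uniqueness in Alexandrov's Theorem
\cite{Ale,LP}. For a sharp vertex $v$, define $\rho_t$ as in
Lemma~\ref{lem:max}, and let $E(t)=\max|\rho_t-\rho_1|$. This function is
continuous, and $E(1)=0$. For $t>0$, Lemma~\ref{lem:max} in both orders
shows that $E(t)\le h^2/4$ implies $E(t)\lesssim\eta^{1/4}$. So $E$ never
reaches $h^2/4$, and $E(0)\lesssim\eta^{1/4}$.

In $\R^3$ the three sharp vertices form a triangle with sides at least
$h_0$. Its angle at $v_i$ is at most $\pi-\delta_i/2$, so its altitudes
are $\gtrsim1$. Place both polyhedra with this triangle in the plane
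$x_3=0$, so that its corners agree to within $\lesssim\eta^{1/4}$. The
squared distances from any point to the three corners agree to the same
order. Hence so do $x_1$, $x_2$, and $x_3^2$. Thus the two values of
$|x_3|$ agree to within some $e\lesssim\eta^{1/8}$.

On a convex surface, each of the sets $\{x_3>e\}$ and $\{x_3<-e\}$ is
connected. On the corresponding set of the other surface $x_3$ does not
vanish, so it has constant sign. Consequently, two points with
$|x_3|>2e$ have equal signs on one surface just when they do on the
other. After a reflection if necessary, the values of $x_3$ agree to
within $5e$ everywhere.
\end{proof}

\section{Shortest Paths on a Polyhedral Surface}\label{sec:paths}

It remains to compute the geodesic data of $M_1$. The difficulty is that
a shortest path may cross the edges of $T$ very many times. When it does
not, the method of Chen and Han \cite{CH} applies. We recall it, because
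our triangulations need not come from $\R^3$.

\begin{lemma}\label{lem:CH}
Suppose all defects are positive, and every shortest path between
vertices crosses edges at most $K$ times. Then the geodesic data can be
found with $O(n^2K^2)$ operations. If the triangles and gluing rotations
are rational, the time on a Turing machine is polynomial in $K$, the
input length, and the number of output bits.
\end{lemma}
\begin{proof}
Fix a source vertex. A \emph{window} of level $k$ is an open interval of
directions whose geodesics cross the same first $k$ edges without meeting
a vertex. We store it together with the unfolded image of the source. At
level $0$ the windows are the corners at the source, and the edges at the
source are recorded as candidate paths. When a window enters a triangle
$ABC$ through $BC$, it either passes to one other side, or is split in
two by a geodesic ending at $A$. We record that geodesic as a candidate.

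Among the windows of one level that are split at the same corner, keep
both halves only for one whose geodesic $g_1$ to $A$ is shortest. Let
$g_2$ belong to another such window, and say $g_1$ arrives between $g_2$
and $AB$. Discard the half of the second window that leaves through $AB$.

To justify this, take a geodesic $g$ in that half. Together with $g_2$
and part of $AB$, it bounds an immersed flat triangle with no vertex
inside. Traced back from $A$, the path $g_1$ enters this triangle, and it
must leave through a point $x$ of $g$. Along $g_1$ the point $x$ is
reached after length $|g_1|-|xA|\le|g_2|-|xA|$. By the triangle
inequality this is less than the length of $g$ up to $x$. So $g$ is not a
shortest path.

Thus each level adds only $O(n)$ windows, and after $K$ levels all
shortest paths are among the candidates. The only tests are orientations
and comparisons of squared lengths, for points obtained by at most $K$
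unfoldings. These can be done exactly in rational arithmetic.
\end{proof}

\begin{lemma}\label{lem:cross}
In an $\eta$-family with $\eta$ sufficiently small, let $I$ be a part of
an edge of $T$ that is a shortest path in $M_0$. Then a shortest path $g$
in $M_1$ crosses $I$ at most three times.
\end{lemma}
\begin{proof}
Work in $M_1$. Lengths along $I$ exceed distances by $O(\eta)$. A short
enough piece of an edge lies in a flat disk or on a ray of the cone
around a vertex, and so is the only shortest path between its ends.
Therefore distinct crossings are at distance $\gtrsim1$.

Suppose $g$ crosses $I$ at $x_1,x_2,x_3,x_4$, in this order. Distances
add along $g$, so these points have the same order along $I$. In
particular, $x_2$ and $x_3$ are at distance $\gtrsim1$ from the ends of
the edge. Follow $g$ from $x_1$ to $x_2$, and then $I$ to $x_3$. This
path is within $O(\eta)$ of being shortest, so it turns at $x_2$ by an
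angle $\lesssim\sqrt\eta$. Hence, after $x_2$, the path $g$ stays inside
one triangle until it is within $\lesssim\sqrt\eta$ of the end of the
edge. It can reach $x_3$ only after that. Its length from $x_2$ to $x_3$
then exceeds that of $I$ between these points, a contradiction.
\end{proof}

\begin{lemma}\label{lem:paths}
In the proof of Theorem~\ref{thm:main}, the geodesic data of $M_1$ can be
computed in time $\tw O(n^4)$ on a real RAM. Under the additional
hypotheses of that theorem, they can be computed on a Turing machine in
time polynomial in $L$, $\chi$, and $\log(1/\eps)$.
\end{lemma}
\begin{proof}
Dubois \cite[Theorem~1.1]{Dub} computes the Delaunay tessellation of a
closed surface, given by $O(n)$ triangles of aspect ratio $r$, in real
RAM time $O(n^3\log^2n\log^4r)$. Apply this to $M_1$ and triangulate the
cells. The vertices can be recognized by their distinct defects.
L\"offler, Ophelders, Silveira, and Staals \cite[Section~4.2]{LOSS} show
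that a shortest path visits each Delaunay triangle $O(1)$ times. So
Lemma~\ref{lem:CH} applies with $K=O(n)$.

On a Turing machine we keep the triangulation $T$, which is rational on
$M_1$ by Lemma~\ref{lem:round}. By Lemma~\ref{lem:cross},
Lemma~\ref{lem:CH} applies with $K=O(n\chi)$.
\end{proof}

\end{document}
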